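\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thm}{Theorem}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\def\mcA{\mathcal{A}}
\def\mcE{\mathcal{E}}
\def\mcF{\mathcal{F}}
\def\mcN{\mathcal{N}}
\def\mcP{\mathcal{P}}
\def\msG{\mathscr{G}}
\def\sC{\mathsf{C}}
\def\sD{\mathsf{D}}
\def\sE{\mathsf{E}}
\def\sH{\mathsf{H}}
\def\eps{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title[Dirichlet forms on infinitely ramified fractals]{Existence and uniqueness of self-similar Dirichlet forms on infinitely ramified fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary 28A80, 31E05}
\keywords{polygon carpets, Dirichlet forms, preserved relations, self-similar sets}

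\begin{abstract}
We give a necessary and sufficient condition for a self-similar set of dimension less than two, with thin cell boundaries, to carry a unique standard self-similar Dirichlet form. It is an analogue of Sabot's criterion that needs neither finite ramification nor symmetry, and it applies to all bordered polygon carpets. For grid carpets with the symmetries of a rectangle, it shows that existence is equivalent to two explicit inequalities between rational numbers.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

We study which self-similar sets $K=\bigcup_{i\in S}\Psi_iK$ carry a Brownian motion. In analytic terms one asks for a \emph{standard form}. This is a local regular Dirichlet form that satisfies
\[\mcE(u)=\sum_{i\in S}\rho_i^{-\theta}\mcE(u\circ\Psi_i)\]
for some $\theta>0$, where $\rho_i$ is the contraction ratio of $\Psi_i$, and whose effective resistance is comparable to $|x-y|^\theta$. Such a form generates a diffusion with sub-Gaussian heat kernel estimates \cite[Theorems 15.10 and 15.11]{Ki1}.

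On a finitely ramified set this is a fixed point problem in finite dimensions. Sabot \cite{Sa} discovered that it is governed by those equivalence relations on the boundary which are preserved by renormalization. His theory was developed further by Metz \cite{Me2} and Peirone \cite{Pe}.

On infinitely ramified sets, existence has been obtained class by class, with the help of symmetry. Barlow and Bass \cite{BB} and Kusuoka and Zhou \cite{KZ} treated Sierpinski carpets, and Cao and Qiu \cite{CQ1} unconstrained carpets. Cao, Qiu and Wang \cite{CQW} treated perfect polygon carpets and certain hollow bordered ones. Other classes appear in \cite{CQW2,Ki2,KO}. Uniqueness is known on symmetric carpets \cite{BBKT,CQ3}; see also \cite{CCQ}. However, Cao and Qiu \cite{CQ2} found a fully symmetric bordered carpet with no standard form. This raised the problem, stressed in \cite{CQW}, of understanding how the geometry decides existence.

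We show that Sabot's mechanism is the answer. Roughly, a \emph{preserved relation} $J$ is a decomposition of $K$ into continua that is invariant under zooming in and out. We attach two exponents to $J$. If all its classes are shorted, the largest resistance in the network of cells of size $s$ grows like $s^{-\theta_{K/J}}$. If everything but its large classes is cut away, the smallest resistances between separated sets grow like $s^{-\theta_J}$.

\begin{thm}\label{th1}
Let $K$ be a self-similar set satisfying \textbf{(A1)}--\textbf{(A3)}, and let $\msG$ be a symmetry group of $K$, possibly trivial. The following are equivalent.

(1). $K$ carries a $\msG$-invariant standard form, and it is unique up to a constant factor.

(2). $\theta_{K/J}<\theta_J$ for every non-trivial preserved relation $J$.

\noindent Moreover, if $\theta_{K/J}>\theta_J$ for some such $J$, then $K$ carries no standard form.
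\end{thm}

The definitions are in Section \ref{sec2}. Conditions \textbf{(A1)}--\textbf{(A3)} ask for the open set condition, dimension less than $2$, linear connectivity, and a thin boundary. They hold for all perfect and all bordered polygon carpets. In the bordered case they remain true if symmetry is dropped and the cells are rotated at will. To our knowledge no criterion of this kind was available for infinitely ramified sets.

The criterion can be used in practice because preserved relations are topological objects that can often be listed. Let $l\geq3$. A \emph{framed carpet} is a connected self-similar set $K\subsetneq[0,1]^2$ such that the squares $\Psi_i[0,1]^2\subset[0,1]^2$ have disjoint interiors, and the $\Psi_i$ include the $4(l-1)$ maps $x\mapsto(x+i)/l$, $i\in\mathbb Z^2$, whose squares line the boundary. It is a \emph{grid carpet} if all the maps have the form $x\mapsto(x+i)/l$, $i\in\mathbb Z^2$.

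For a grid carpet, let $N_1$ be the number of columns that contain $l$ squares. Form a network whose nodes are the components of the union of the vertical sides of the squares, each square being a unit resistor between its two vertical sides. Let $R_1$ be its resistance between the left and right sides of $[0,1]^2$. Define $N_2,R_2$ by exchanging the coordinates.

\begin{thm}\label{th2}
Let $K$ be a grid carpet whose pattern is symmetric in the two midlines of $[0,1]^2$. Then $K$ carries a standard form if and only if
\[N_1R_1<l\quad\text{and}\quad N_2R_2<l.\]
In this case the standard form invariant under the two reflections is unique up to a constant factor.
\end{thm}

For example, remove a centered block of width $a$ and height $b$ from the $l\times l$ grid. Then $N_1=l-a$ and $R_1=\frac{l-a}{l}+\frac a{l-b}$, so a standard form exists exactly when
\[b(2l-a)<l^2\quad\text{and}\quad a(2l-b)<l^2.\]
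It exists for $(l,a,b)=(7,1,3)$. It does not exist for $(5,1,3)$, nor in the critical case $(12,6,8)$.

\begin{thm}\label{th3}
Let $K$ be a framed carpet whose squares are permuted by all isometries of $[0,1]^2$. Then $K$ carries a standard form invariant under these isometries, unique up to a constant factor.
\end{thm}

The inner squares here may have any sizes, positions and orientations. The carpets of \cite{CQ1,CQ3} are those in which they are translates of the frame squares.

One point is left open. If $\theta_{K/J}=\theta_J$ for some $J$, Theorem \ref{th1} says that existence or uniqueness fails, but not which. Both occur: existence fails in the critical example above, and uniqueness fails on the Vicsek set with trivial $\msG$ \cite{Me1}.

As in \cite{KZ,CQW}, existence follows once the product of a capacity constant and a resistance constant is bounded. If it is not, we pass to the limit along scales at which the product sets a record. The limits of functions with the smallest possible order of energy form an algebra, and this algebra defines $J$. The record property then forces $\theta_J\leq\theta_{K/J}$. Applied to differences of two forms, a device from \cite{BBKT}, the same argument gives uniqueness. For the converse, a relation violating (2) is shown to split the energy into two self-similar parts.

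The paper is organized as follows. Section \ref{sec2} contains the definitions. Section \ref{sec3} is a short version of the Kusuoka--Zhou construction in our setting. Section \ref{sec4} deals with the cell boundaries. The two directions of Theorem \ref{th1} are proved in Sections \ref{sec5} and \ref{sec6}, and Theorems \ref{th2} and \ref{th3} in Section \ref{sec7}. The appendix checks the hypotheses for polygon carpets.

We write $a\lesssim b$ if $a\leq Ab$ for a constant $A$ that, unless stated otherwise, depends only on the self-similar set. The notation $a\asymp b$ means $a\lesssim b\lesssim a$.

\section{Geometry and preserved relations}\label{sec2}

Let $\Psi_i$, $i\in S$, be finitely many contracting similarities of $\mathbb R^d$, with ratios $\rho_i$ and attractor $K$. We normalize distances so that $\diam K=1$. Topological notions, open balls $B(x,t)$ and open $t$-neighborhoods $U_t(Y)$ are taken in $K$. A \emph{continuum} is a non-empty compact connected set.

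\medskip\noindent\textbf{Basic notations.}

(1). For a word $w\in W_n=S^n$, let $\Psi_w=\Psi_{w_1}\circ\cdots\circ\Psi_{w_n}$, let $\rho_w$ be its ratio, and let $K_w=\Psi_wK$. Put $\rho_*=\min_i\rho_i$.

(2). For $s>0$, $\Lambda_s$ is the set of words $w$ such that $\rho_w\leq s$ and no proper prefix of $w$ has this property. Thus $\Lambda_s=\{\emptyset\}$ for $s\geq1$.

(3). For $u\in C(K)$ and $Y\subset K$, put
\[E_s(u)=\sum_{w\in\Lambda_s}(\osc_{K_w}u)^2,\qquad E_s(u;Y)=\sum_{w\in\Lambda_s,\ \dist(K_w,Y)\leq s}(\osc_{K_w}u)^2.\]

(4). A \emph{condenser} is a pair $(P,Q)$ of disjoint non-empty compact subsets of $K$. Its \emph{test functions} are the continuous $u:K\to[0,1]$ with $u|_P=1$ and $u|_Q=0$. An \emph{$(x,t)$-cutoff} is a continuous $\psi:K\to[0,1]$ equal to $1$ on $B(x,t)$ and to $0$ off $B(x,2t)$.

(5). A \emph{symmetry group} is a group $\msG$ of isometries of $K$ such that each $g\in\msG$ admits a permutation $\sigma$ of $S$ with $\Psi_{\sigma(i)}^{-1}\circ g\circ\Psi_i\in\msG$ for all $i$. We fix one. Note that $E_s(u\circ g)=E_s(u)$.

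\medskip
Our first two assumptions are the following.

\medskip\noindent\textbf{(A1).} There is a non-empty bounded open $O\subset\mathbb R^d$ such that the $\Psi_iO$ are disjoint subsets of $O$. The Hausdorff dimension $d_H$ of $K$ is less than $2$.

\medskip\noindent\textbf{(A2).} Any $x,y\in K$ lie in a continuum $Z\subset K$ with $\diam Z\lesssim|x-y|$.

\medskip
Let $\mu$ be the normalized Hausdorff measure on $K$, and put
\[\kappa=2-d_H,\qquad K^o=K\cap O,\qquad\partial K=K\setminus O,\qquad K_w^o=\Psi_wK^o.\]
Since $K\subset\overline O$, the set $K^o_w=K\cap\Psi_wO$ is open, lies in $K^o$, and misses $K_v$ whenever $v$ and $w$ are incomparable. Hence
\begin{equation}\label{eq21}
\text{a continuum that meets $K_w$ and misses $\Psi_w\partial K$ lies in $K_w^o$.}
\end{equation}
In particular $\partial K\neq\emptyset$. By the open set condition, a ball of radius $t\geq s$ meets $\lesssim(t/s)^{d_H}$ cells of $\Lambda_s$. The oscillation of $u$ on a continuum is at most the sum of its oscillations on the cells that meet it. So there is a constant $L_0$ such that
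\begin{equation}\label{eq22}
(\osc_{B(x,8s)}u)^2\lesssim\sum_{w\in\Lambda_s,\ K_w\subset B(x,L_0s)}(\osc_{K_w}u)^2.
\end{equation}
For the same reason $E_s\asymp E_{s'}$ when $s\asymp s'$. Also $E_s(u)=\sum_iE_{s/\rho_i}(u\circ\Psi_i)$ for $s<1$, and therefore
\begin{equation}\label{eq23}
E_{st}(u)\asymp\sum_{w\in\Lambda_t}E_s(u\circ\Psi_w),\qquad s,t\leq1.
\end{equation}

Let $D_s$ be the supremum of $(\osc_Ku)^2/E_s(u)$ over non-constant $u\in C(K)$. It lies between $1/\#\Lambda_s$ and $\#\Lambda_s$, and $D_{st}\lesssim D_sD_t$ by \eqref{eq23}. By Fekete's lemma,
\begin{equation}\label{eq24}
\theta_K=\lim_{s\to0}\frac{\log D_s}{\log(1/s)}\quad\text{exists, and}\quad D_s\gtrsim s^{-\theta_K}\text{ for }s\leq1.
\end{equation}

\medskip\noindent\textbf{(A3).} The upper box dimension $d_\partial$ of $\partial K$ satisfies $d_\partial<1$ or $d_\partial+\theta_K<2$.

\begin{proposition}\label{prop21}
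Let $\Pi\subset\mathbb R^2$ be a convex polygon with interior $O$. Assume that the polygons $\Psi_i\Pi\subset\Pi$ have disjoint interiors and do not cover $\Pi$, and that $K$ is connected.

(a). If these polygons cover $\partial\Pi$, then \textbf{(A1)}--\textbf{(A3)} hold, and $\theta_K<1$.

(b). If $K$ contains no side of $\Pi$, then \textbf{(A1)} holds and $d_\partial<1$.
\end{proposition}

The proof is in the appendix. Perfect polygon carpets fall under (a) or (b), and they satisfy \textbf{(A2)} by \cite[Proposition 2.7]{CQW}. We assume \textbf{(A1)}--\textbf{(A3)} from now on, although \textbf{(A3)} is not used before Section \ref{sec4}.

For a closed equivalence relation $J\subset K\times K$, let $[x]$ be the class of $x$. Let $X_J^\delta$ be the union of the classes of diameter at least $\delta$, which is compact, and put $X_J=\bigcup_{\delta>0}X_J^\delta$.

\begin{definition}[Preserved relations]\label{def22}
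A closed equivalence relation $J$ is \emph{preserved} if the following hold.

\textbf{(J1).} If $xJy$, then $(\Psi_ix)J(\Psi_iy)$ and $(gx)J(gy)$ for all $i\in S$ and $g\in\msG$.

\textbf{(J2).} The classes are connected, and each continuum in $X_J$ lies in one class.

\textbf{(J3).} Let $x\in X_J$ and $n\geq1$. Let $\phi$ be a map on the union of the cells $K_w\ni x$, $w\in W_n$, such that $\phi\circ\Psi_w\in\msG$ for each of them. Then $\phi(x)\in X_J$.

\noindent We call $J$ \emph{non-trivial} if $X_J\neq\emptyset$ and $J\neq K\times K$.
\end{definition}

The main case of \textbf{(J3)} is that of a single cell:
\begin{equation}\label{eq25}
y\in K^o\text{ and }\Psi_wy\in X_J\quad\Longrightarrow\quad y\in X_J.
\end{equation}
The general case lets us fold neighboring cells onto each other in Section \ref{sec7}.

\begin{definition}[Shorting and cutting exponents]\label{def23}
Let $J$ be a non-trivial preserved relation.

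(a). Define $D_s^J$ like $D_s$, using only functions that are constant on every class. Put
\[\theta_{K/J}=\lim_{s\to0}\frac{\log D^J_s}{\log(1/s)}.\]

(b). Let $R_s^Y(P,Q)^{-1}$ be the infimum of $E_s(u;Y)$ over the test functions of a condenser $(P,Q)$. Put
\[\theta(Y)=\inf_{(P,Q)}\liminf_{s\to0}\frac{\log R_s^Y(P,Q)}{\log(1/s)},\qquad\theta_J=\inf_{\delta>0}\theta(X_J^\delta).\]
\end{definition}

By \textbf{(J1)}, the proof of \eqref{eq24} applies to $D_s^J$. So the limit in (a) exists and $D_s^J\gtrsim s^{-\theta_{K/J}}$. Clearly $\theta_{K/J}\leq\theta_K$.

We will use the boundary bumping theorem \cite[Chapter V]{Na}: if a continuum $Z$ contains a point $z$ of an open set $V$ and $Z\not\subset V$, then some subcontinuum of $Z\cap\overline V$ joins $z$ to the boundary of $V$.

\begin{lemma}\label{lemma24}
Let $J$ be preserved, $y\in K^o$, $\Psi_wy\in X_J^\delta$ and $\rho_w<\delta$. Then $[y]$ meets $\partial K$.
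\end{lemma}
\begin{proof}
For small $r>0$, the set $V=\{z:\dist(z,\partial K)>r\}$ contains $y$. The open set $\Psi_wV$ does not contain $[\Psi_wy]$, so a subcontinuum of $[\Psi_wy]\cap\Psi_w\overline V$ joins $\Psi_wy$ to its boundary. The preimage of this subcontinuum lies in $[y]$, by \eqref{eq25} and \textbf{(J2)}. Thus $\dist([y],\partial K)\leq r$. Let $r\to0$.
\end{proof}

\begin{lemma}\label{lemma25}
Let $f\in C(K)$ satisfy $E_t(f)=O(t^\kappa)$ as $t\to0$. Then for Lebesgue almost every $c$, every continuum in $f^{-1}(c)$ is a point.
\end{lemma}
\begin{proof}
Let $n_t(c)$ be the number of $w\in\Lambda_t$ with $c\in f(K_w)$. Then
\[\int t\,n_t(c)\,dc\leq t\big(\#\Lambda_t\cdot E_t(f)\big)^{1/2}=O(t^\kappa).\]
By Fatou's lemma, $\liminf_{t\to0}t\,n_t(c)=0$ for almost every $c$. But $t\,n_t(c)\geq\diam Z$ for each continuum $Z\subset f^{-1}(c)$.
\end{proof}

\section{Standard forms and condition \textbf{(B)}}\label{sec3}

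The ideas of this section are those of \cite{KZ}; see also \cite[Section 3]{CQW} and \cite{Ki2}. We give proofs because we need estimates that are uniform over all standard forms.

\begin{definition}[Standard forms]\label{def31}
A strongly local regular Dirichlet form $(\mcE,\mcF)$ on $L^2(K,\mu)$ with $\mcF\subset C(K)$ is \emph{standard} if the following hold for some $\theta>0$.

(a). A continuous $u$ is in $\mcF$ if and only if all $u\circ\Psi_i$ are, and then $\mcE(u)=\sum_i\rho_i^{-\theta}\mcE(u\circ\Psi_i)$.

(b). The resistance $\sup\{|u(x)-u(y)|^2:\mcE(u)\leq1\}$ lies between two positive multiples of $|x-y|^\theta$.
\end{definition}

We set $\mcE=\infty$ off $\mcF$. Let $\Gamma(u)$ be the energy measure of $u$, with total mass $\mcE(u)$. We use its chain rule and locality \cite[Section 3.2]{FOT}, and the fact that its image under $u$ is absolutely continuous \cite[Theorem 4.3.8]{CF}. By (a), $\Gamma(u)=\sum_i\rho_i^{-\theta}(\Psi_i)_*\Gamma(u\circ\Psi_i)$.

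A standard form has $(x,t)$-cutoffs of energy $O(t^{-\theta})$, uniformly in $x$. Indeed, for $|y-z|\geq t$, (b) gives a function of energy $O(t^{-\theta})$ equal to $1$ at $y$ and to $0$ at $z$. By (b) again, it exceeds $2/3$ on $B(y,ct)$ and is below $1/3$ on $B(z,ct)$, for a fixed $c>0$. Rescale and truncate it. Then take the maximum over $y$ of the minimum over $z$, where $y$ and $z$ run through $ct$-nets of $B(x,t)$ and $B(x,4t)\setminus B(x,2t)$. Finally replace the result by $0$ off $B(x,3t)$.

It is convenient to treat networks and standard forms together.

\begin{definition}[Schemes]\label{def32}
A \emph{scheme} is one of the following families of measures $\Gamma_s(u)$, $s>0$.

(a). The \emph{discrete scheme} $\Gamma_s(u)=\sum_{w\in\Lambda_s}(\osc_{K_w}u)^2\delta_{\Psi_wp}$, where $p\in K$ is fixed.

(b). The scheme $\Gamma_s(u)=s^\theta\Gamma(u)$ of a standard form.

\noindent We write $\sE_s(u)$ for the total mass of $\Gamma_s(u)$, and put
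\[\sD_s=\sup_u\frac{(\osc_Ku)^2}{\sE_s(u)},\qquad \sC_s=\sup_{x\in K,\ t\leq1}\ \inf_{\psi}\ \sE_{st}(\psi),\qquad\sH_s=\sC_s\sD_s,\]
where $u$ is non-constant and $\psi$ is an $(x,t)$-cutoff. For the discrete scheme we write $E_s,D_s,C_s,H_s$.
\end{definition}

These constants are positive and finite. For a standard form, $\sH_s$ does not depend on $s$. Every scheme satisfies
\begin{equation}\label{eq31}
\sE_s(u)=\sum_{i\in S}\sE_{s/\rho_i}(u\circ\Psi_i),\qquad s<1,
\end{equation}
and has the following contraction property.

\medskip\noindent\textbf{(P).} Let $V\subset K$ be a Borel set, $h>s$ and $a_j\geq0$. Let $v,u_1,\dots,u_n$ have finite energy, and suppose that
\[|v(x)-v(y)|^2\leq\sum_ja_j|u_j(x)-u_j(y)|^2\qquad\text{for }x,y\in B(z,h),\ z\in V.\]
Then $\Gamma_s(v)\leq\sum_ja_j\Gamma_s(u_j)$ on $V$. If $V=K$, then $v$ has finite energy automatically.

\medskip
For the discrete scheme this is immediate. For a standard form, $v$ is locally a $1$-Lipschitz function of $(\sqrt{a_j}u_j)_j$, and one applies the chain rule to smooth approximations of that function.

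Given $t\leq1$, take a maximal $t$-separated set $\{x_j\}\subset K$ and $(x_j,t)$-cutoffs $\psi_j$ of finite energy. For $u\in C(K)$ put
\[I_tu=\frac{\sum_ju(x_j)\psi_j}{\sum_j\psi_j},\qquad\omega_j=\osc_{B(x_j,8t)}u.\]
The value $I_tu(x)$ is an average of values of $u$ on $B(x,2t)$. So $\|I_tu-u\|_\infty^2\lesssim E_t(u)$ by \eqref{eq22}, and $I_tu\to u$ uniformly as $t\to0$. Put $L=L_0+4$.

\begin{lemma}\label{lemma33}
For every scheme and $s\leq t$, we have $\Gamma_s(I_tu)\lesssim\sum_j\omega_j^2\Gamma_s(\psi_j)$. Consequently, for Borel sets $V\subset U_t(Y)$,
\begin{equation}\label{eq32}
\Gamma_s(I_tu)(V)\lesssim\max_j\Gamma_s(\psi_j)(V)\sum_{w\in\Lambda_t,\ K_w\subset U_{Lt}(Y)}(\osc_{K_w}u)^2.
\end{equation}
In particular the $\psi_j$ can be chosen so that $\sE_s(I_tu)\lesssim\sC_{s/t}E_t(u)$.
\end{lemma}
\begin{proof}
We have
\[I_tu(x)-I_tu(y)=\frac{\sum_j\big(u(x_j)-I_tu(y)\big)\big(\psi_j(x)-\psi_j(y)\big)}{\sum_j\psi_j(x)},\]
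and the denominator is at least $1$. For $x,y\in B(z,2t)$ only the boundedly many $x_j\in B(z,4t)$ contribute, and for them $|u(x_j)-I_tu(y)|\leq\omega_j$. Now apply \textbf{(P)}. Since $\Gamma_s(\psi_j)$ lives within distance $3t$ of $x_j$, \eqref{eq32} follows from \eqref{eq22}.
\end{proof}

\begin{lemma}\label{lemma34}
(a). For $s,t\leq1$ we have $C_s\lesssim s^\kappa$ and $D_t\lesssim C_sD_{st}$. In particular $\theta_K\geq\kappa$.

(b). Every standard form has exponent $\theta=\theta_K$, and its scheme satisfies $D_s\lesssim\sH_1s^{-\theta}$ for $s\leq1$. For all $u\in C(K)$,
\begin{equation}\label{eq33}
\sD_1^{-1}\sup_{s\leq1}s^{-\theta}E_s(u)\leq\mcE(u)\lesssim\sC_1\liminf_{s\to0}s^{-\theta}E_s(u).
\end{equation}
\end{lemma}
\begin{proof}
(a). The first bound comes from Lipschitz cutoffs. Take $u$ with $\osc_Ku=1$ and $E_t(u)\leq2/D_t$. If $D_t$ exceeds a suitable constant, then $\osc_KI_tu\geq1/2$, while $E_{st}(I_tu)\lesssim C_s/D_t$. Otherwise test $D_{st}$ with an $(x,t/4)$-cutoff, which gives $1\lesssim C_sD_{st}$.

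(b). The first inequality in \eqref{eq33} follows by summing $(\osc_{K_w}u)^2\leq\sD_1\mcE(u\circ\Psi_w)$ over $\Lambda_s$. The second follows from $\mcE(I_su)\lesssim\sC_1s^{-\theta}E_s(u)$ and lower semicontinuity. The last bound also gives $(\osc_Ku)^2\lesssim(1+\sH_1s^{-\theta})E_s(u)$, and $\sH_1\geq4^{-\theta}$. On the other hand, a non-constant $u\in\mcF$ shows that $s^\theta D_s$ is bounded below. Hence $\theta=\theta_K$ and $D_s\lesssim\sH_1s^{-\theta}$.
\end{proof}

It follows that $\sE_s\asymp\sE_{s'}$ for $s\asymp s'$, uniformly over all schemes. Using \eqref{eq31} and Lemma \ref{lemma34}, we obtain for every scheme
\begin{equation}\label{eq34}
E_t(u)\lesssim\sD_{s/t}\sE_s(u)\lesssim t^\kappa\,\sD_s\sE_s(u),\qquad s\leq t\leq1.
\end{equation}
We will combine this with the following consequence of \eqref{eq22} and the Arzel\`a--Ascoli theorem. A bounded sequence $u_k\in C(K)$ has a uniformly convergent subsequence whenever
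\begin{equation}\label{eq35}
\lim_{t\to0}\limsup_{k\to\infty}E_t(u_k)=0.
\end{equation}

Our version of the Kusuoka--Zhou condition is

\medskip\noindent\textbf{(B).} $\sup_{s\leq1}H_s<\infty$.

\begin{proposition}\label{prop35}
Under \textbf{(B)} there is a $\msG$-invariant standard form.
\end{proposition}
\begin{proof}
Write $\theta=\theta_K$. Lemma \ref{lemma34}(a) gives $D_sD_t\lesssim D_{st}$, so $D_s\asymp s^{-\theta}$ and $C_s\lesssim s^\theta$. By \eqref{eq34}, $t^{-\theta}E_t\lesssim s^{-\theta}E_s$ for $s\leq t\leq 1$. Hence
\[\mcN(u):=\sup_{s\leq1}s^{-\theta}E_s(u)\lesssim\liminf_{s\to0}s^{-\theta}E_s(u).\]
Let $\mcF=\{u\in C(K):\mcN(u)<\infty\}$. It is an algebra, and $|u(x)-u(y)|^2\lesssim|x-y|^\theta\mcN(u)$ by \eqref{eq22}. Since $\mcN$ is lower semicontinuous, $\mcF$ is complete for the norm $(\mcN(u)+\|u\|_{L^2}^2)^{1/2}$.

Take $(x,t)$-cutoffs $\psi_s$ with $E_{st}(\psi_s)\lesssim s^\theta$. By \eqref{eq35} a subsequence converges as $s\to0$, and the limit is a cutoff with $\mcN\lesssim t^{-\theta}$. So $\mcF$ is dense in $C(K)$, and $\mcN$ satisfies Definition \ref{def31}(b).

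It remains to replace $\mcN$ by a self-similar quadratic form. Put
\[q(u)=\iint|u(x)-u(y)|^2\,d\mu(x)\,d\mu(y),\qquad q_s(u)=s^{-\theta}\sum_{w\in\Lambda_s}q(u\circ\Psi_w)\leq\mcN(u).\]
By compactness, for each $\eta>0$ there is $A_\eta$ with $(\osc_Ku)^2\leq\eta\mcN(u)+A_\eta q(u)$. By \eqref{eq31} and the superadditivity of $\liminf$, we have $\sum_{w\in\Lambda_s}\rho_w^{-\theta}\mcN(u\circ\Psi_w)\lesssim\mcN(u)$. Therefore
\[s^{-\theta}E_s(u)\lesssim\eta\mcN(u)+A_\eta q_s(u).\]
Taking $\eta$ small gives $\mcN\lesssim\liminf_{s\to0}q_s$ on $\mcF$.

Let $\mcE(u)$ be the limit of $\frac1n\int_0^nq_{e^{-a}}(u)\,da$ along a fixed free ultrafilter. Then $\mcE\asymp\mcN$. The form $\mcE$ is quadratic, Markovian and $\msG$-invariant, because each $q_s$ is. It is strongly local because the cells shrink. It is self-similar because $q_s(u)=\sum_i\rho_i^{-\theta}q_{s/\rho_i}(u\circ\Psi_i)$ for $s<1$.
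\end{proof}

\section{Cutoff functions near cell boundaries}\label{sec4}

Cells may meet in infinitely many different ways, so $\sC_s$ involves infinitely many local configurations. In this section we reduce them to finitely many condensers. This does the work of the building bricks in \cite{CQ1,CQW}. The idea that the cell boundaries conduct too little to matter is already present in \cite[Lemma 7.2]{CQW}.

Fix $\beta>\theta_K$, with $\beta<2-d_\partial$ in case $d_\partial\geq1$. Let $\mcP_\eps$ be the finite set of condensers $(P,Q)$ such that $P$ and $Q$ are unions of cells of $\Lambda_{\eps/3}$ and $Q\supset U_\eps(\partial K)$. For a test function $\varphi$ of such a condenser, let $\varphi^w$ equal $\varphi\circ\Psi_w^{-1}$ on $K_w$ and $0$ elsewhere. It is continuous and vanishes on the cells incomparable with $w$.

\begin{lemma}\label{lemma41}
Let $\eps>0$ be small enough, $x\in K$ and $t\leq1$. Given a scheme, choose a test function $\varphi_{P,Q}$ for each $(P,Q)\in\mcP_\eps$ and a $(y,\eps t)$-cutoff $\psi_y$ for each $y\in K$, all of finite energy. Then there is an $(x,t)$-cutoff $\psi$ such that for $s\leq\eps t$,
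\[\Gamma_s(\psi)\leq\sum_yb_y\Gamma_s(\psi_y)+\sum_{w\in\Lambda_t}\sum_{(P,Q)\in\mcP_\eps}c_{w,P,Q}\,\Gamma_s(\varphi_{P,Q}^w).\]
The sums are finite, the coefficients are non-negative, $\sum b_y\lesssim\eps^\beta$ and $\sum c_{w,P,Q}\lesssim1$.
\end{lemma}
\begin{proof}
Let $\{x_j\}$ be a maximal $\eps t$-separated set. Call a point $x_j\in B(x,2t)$ \emph{inner} if $B(x_j,3\eps t)\subset K_w^o$ for some $w\in\Lambda_t$, and \emph{outer} otherwise. By \textbf{(A2)} and \eqref{eq21}, an outer point of $K_w$ lies within distance $\lesssim\eps t$ of $\Psi_w\partial K$. So for any fixed $\alpha>d_\partial$ there are $\lesssim\eps^{-\alpha}$ outer points.

Let $u(y)=\chi(|y-x|/t)$, where $\chi$ is non-increasing and $4$-Lipschitz, $\chi=1$ on $[0,5/4]$ and $\chi=0$ on $[7/4,\infty)$. We take $\psi=I_{\eps t}u$. For $\eps\leq1/32$ it is an $(x,t)$-cutoff, and $\omega_j=0$ unless $x_j\in B(x,2t)$. Since $\omega_j\lesssim\eps$, we have $\sum_j\omega_j^2\lesssim\eps^\kappa\leq1$. We can also arrange that
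\[\sum_{x_j\text{ outer}}\omega_j^2\lesssim\eps^\beta.\]
If $d_\partial\geq1$, take $\alpha=2-\beta$. If $d_\partial<1$, take $\alpha<1$. Then the intervals of length $16\eps$ centered at the numbers $|x_j-x|/t$, $x_j$ outer, have total length at most $1/4$ for small $\eps$. We choose $\chi$ constant on each of them, and the sum vanishes.

At an inner point $x_j$ we use a special cutoff. Let $y=\Psi_w^{-1}x_j$ and $r=\eps t/\rho_w\geq\eps$, so that $B(y,3r)\subset K^o$. Let $P$ and $Q$ be the unions of the cells of $\Lambda_{\eps/3}$ that meet $B(y,r)$ and $K\setminus B(y,2r)$, respectively. Then $(P,Q)\in\mcP_\eps$, and $\varphi^w_{P,Q}$ is an $(x_j,\eps t)$-cutoff. At all other points we use $\psi_{x_j}$. Lemma \ref{lemma33} finishes the proof.
\end{proof}

Let $\operatorname{cap}_s(P,Q)$ be the infimum of $\sE_s$ over the test functions of $(P,Q)$. Since $\sE_{st}(\varphi^w)\asymp\sE_s(\varphi)$ for $w\in\Lambda_t$, the lemma gives
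\begin{equation}\label{eq41}
\sC_s\lesssim\eps^\beta\,\sC_{s/\eps}+\max_{(P,Q)\in\mcP_\eps}\operatorname{cap}_s(P,Q),\qquad s\leq\eps.
\end{equation}
The constant depends neither on $\eps$ nor on the scheme.

\section{From the criterion to existence and uniqueness}\label{sec5}

The next proposition is the main step of the paper.

\begin{proposition}\label{prop51}
For each $k$, take either the discrete scheme or the scheme of a $\msG$-invariant standard form, and denote its constant $\sH_s$ by $\sH^k_s$. Suppose that $s_k\to0$ and
\begin{equation}\label{eq51}
\sH^k_{s_k}\to\infty,\qquad\sH^k_s\leq2\sH^k_{s_k}\quad\text{for }s_k\leq s\leq1.
\end{equation}
Then there is a non-trivial preserved relation $J$ with $\theta_J\leq\theta_{K/J}$.
\end{proposition}
\begin{proof}
We omit the superscript $k$ from the constants of the schemes, and put $\widehat E_k=\sD_{s_k}\sE_{s_k}$. Choose functions $f_k^*$ with range $[0,1]$ and $\widehat E_k(f_k^*)\leq2$. By \eqref{eq34} and \eqref{eq35}, we may assume that they converge uniformly to some $f^*$.

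Let $\mcA$ be the set of uniform limits of sequences $f_k$ with $\limsup_k\widehat E_k(f_k)<\infty$. By \textbf{(P)} it is an algebra, and it contains $1$ and $f^*$. Define
\[xJy\iff f(x)=f(y)\text{ for all }f\in\mcA.\]
This is a closed equivalence relation, and $J\neq K\times K$ because $f^*$ is not constant. The quotient $K/J$ is compact and metrizable. By the Stone--Weierstrass theorem, $\mcA$ is dense in $C(K/J)$.

\medskip\noindent\textit{Claim 1. Let $V$ be an open neighborhood of $x$ whose boundary misses $[x]$. Then there are $g_k$ vanishing off $V$, with $\limsup_k\widehat E_k(g_k)<\infty$, that converge uniformly to a function positive at $x$. In particular $[x]\subset V$.}

\medskip
By density there is $f=\lim f_k\in\mcA$ with $f(x)>0$ and $f<-1$ on the boundary of $V$. The parts of $\{f\geq-1\}$ inside and outside $V$ are compact, hence at distance at least $2h$ for some $h>0$. Put $g_k=f_k^+1_V$. For large $k$, on each ball of radius $h$ the function $g_k$ equals either $f_k^+$ or $0$. So $\widehat E_k(g_k)\leq\widehat E_k(f_k)$ by \textbf{(P)}. (A similar cutting argument is used in \cite[Proposition 4.4]{CQW}.)

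\medskip\noindent\textit{Claim 2. $J$ is preserved.}

\medskip
By \eqref{eq31} and symmetry, $\mcA$ is stable under $f\mapsto f\circ\Psi_i$ and under $f\mapsto f\circ g$ for $g\in\msG$. This gives \textbf{(J1)}.

If a class were the union of two disjoint non-empty compact sets, a small neighborhood of one of them would contradict Claim 1. So the classes are connected. By \eqref{eq34}, each $f\in\mcA$ satisfies $E_t(f)=O(t^\kappa)$. By Lemma \ref{lemma25}, $f(X_J)$ is a null set, so $f$ is constant on each continuum in $X_J$. This gives \textbf{(J2)}.

Let $\phi$ be a map as in \textbf{(J3)}, defined near a point $x$, and suppose $\phi(x)\notin X_J$. Apply Claim 1 to $\phi(x)$ and $V=B(\phi(x),r)$. The functions $g_k\circ\phi$ vanish off $B(x,r)$. For small $r$ this ball meets only those cells of $W_n$ that contain $x$, so the functions extend continuously by zero. On each cell of $W_n$ the extension is either zero or a copy of $g_k$ composed with a symmetry. By \eqref{eq31} the limit belongs to $\mcA$, so $[x]\subset B(x,r)$. Letting $r\to0$ gives $x\notin X_J$. This proves \textbf{(J3)}.

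\medskip\noindent\textit{Claim 3. For every $t\leq1$ we have $\limsup_k\sC_{s_k/t}/\sC_{s_k}\lesssim D_t^J$.}

\medskip
By the first inequality of \eqref{eq34},
\[\frac1{D_t^J}\leq E_t(f^*)=\lim_kE_t(f_k^*)\lesssim\liminf_k\frac{\sD_{s_k/t}}{\sD_{s_k}}.\]
By \eqref{eq51}, $\sC_{s_k/t}/\sC_{s_k}\leq2\sD_{s_k}/\sD_{s_k/t}$. The claim follows.

\medskip
Since $\eps^\beta D_\eps^J\leq\eps^\beta D_\eps\to0$, Claim 3 lets us fix $\eps$ so that the first term on the right of \eqref{eq41} can be absorbed when $s=s_k$ and $k$ is large. Thus there is one condenser $(P,Q)$ such that
\begin{equation}\label{eq52}
\sC_{s_k}\lesssim\operatorname{cap}_{s_k}(P,Q)\qquad\text{for infinitely many }k.
\end{equation}
Put $\delta=\dist(P,Q)$ and $Y=X_J^\delta$. Let $P',Q'$ be the closed $\delta/3$-neighborhoods of $P,Q$. We now show that the capacity of $(P,Q)$ is carried by $Y$.

\medskip\noindent\textit{Claim 4. Let $t<\delta/6$, and let $u$ be a test function of $(P',Q')$. Then, as $k\to\infty$,}
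\[\operatorname{cap}_{s_k}(P,Q)\lesssim\sC_{s_k/t}\,E_{Lt}(u;Y)+o(\sC_{s_k}).\]

Let $v_k=I_tu$, formed with cutoffs that satisfy $\sE_{s_k}(\psi_j)\leq2\sC_{s_k/t}$. It is a test function of $(P,Q)$. By \eqref{eq32},
\[\Gamma_{s_k}(v_k)(U_t(Y))\lesssim\sC_{s_k/t}\,E_{Lt}(u;Y).\]
We modify $v_k$ away from $Y$. Let $\pi:K\to K/J$ be the projection, and let $\bar d$ be a metric on $K/J$. A class that meets both $P$ and $Q$ lies in $Y$. So $\bar d(\pi z,\pi P)+\bar d(\pi z,\pi Q)$ has a positive lower bound for $z\notin U_{t/2}(Y)$. For large $M$, the functions
\[a(z)=M\bar d(\pi z,\pi Q)-1,\qquad b(z)=2-M\bar d(\pi z,\pi P)\]
therefore satisfy $a\geq b+1$ off $U_{t/2}(Y)$. As $\mcA$ is dense in $C(K/J)$, for large $k$ there are $a_k,b_k$ within $1/2$ of $a,b$, with $\widehat E_k(a_k)$ and $\widehat E_k(b_k)$ bounded.

The function $z_k=(v_k\vee a_k)\wedge b_k$ is at least $1$ on $P$ and at most $0$ on $Q$, and it equals $b_k$ off $U_{t/2}(Y)$. Applying \textbf{(P)} on $U_t(Y)$ and on its complement, we get for large $k$
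\[\operatorname{cap}_{s_k}(P,Q)\leq\sE_{s_k}(z_k)\leq\Gamma_{s_k}(v_k)(U_t(Y))+\sE_{s_k}(a_k)+\sE_{s_k}(b_k).\]
The last two terms are $O(1/\sD_{s_k})$, which is $o(\sC_{s_k})$ by \eqref{eq51}. This proves Claim 4.

\medskip
Combine \eqref{eq52} with Claims 3 and 4, divide by $\sC_{s_k}$, and let $k\to\infty$. We find $1\lesssim D_t^JE_{Lt}(u;Y)$, with a constant independent of $t$ and $u$. Hence $Y\neq\emptyset$, so $J$ is non-trivial. Moreover $R^Y_{Lt}(P',Q')\lesssim D_t^J$ for all small $t$, and so $\theta_J\leq\theta_{K/J}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}, (2) implies (1)]
Suppose that \textbf{(B)} fails. Since $H_s$ is bounded on $[1/k,1]$, we can choose $s_k$ in this interval with $H_{s_k}\geq\frac12\sup_{[1/k,1]}H_s$. Then $s_k\to0$ and \eqref{eq51} holds, so Proposition \ref{prop51} contradicts (2). Thus \textbf{(B)} holds, and Proposition \ref{prop35} gives existence.

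Let $\mcE$ and $\mcE'$ be $\msG$-invariant standard forms. By Lemma \ref{lemma34}, they have the same exponent and domain, and are comparable. Let $a$ and $b$ be the infimum and supremum of $\mcE'/\mcE$ over non-constant functions, and suppose $a<b$.

Following \cite{BBKT}, consider $\mcE^c=\mcE'-c\mcE$ for $0<c<a$. This form is self-similar, strongly local, $\msG$-invariant and comparable to $\mcE$. It is also Markovian. Indeed, if $v=(u\vee0)\wedge1$, then $v$ and $u-v$ are orthogonal for both $\mcE$ and $\mcE'$ by the chain rule. Hence $\mcE^c(u)=\mcE^c(v)+\mcE^c(u-v)\geq\mcE^c(v)$. So $\mcE^c$ is standard, and \eqref{eq33} gives
\[\frac{b-c}{a-c}=\frac{\sup\mcE^c/\mcE}{\inf\mcE^c/\mcE}\lesssim\sH_1(\mcE^c)\,\sH_1(\mcE).\]
If $c_k\uparrow a$, the schemes of the forms $\mcE^{c_k}$ therefore satisfy \eqref{eq51} with $s_k=1/k$. Again Proposition \ref{prop51} contradicts (2).
\end{proof}

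\section{From uniqueness to the criterion}\label{sec6}

In this section $\mcE$ is a fixed standard form, $\theta=\theta_K$, and constants may depend on $\mcE$. Self-similarity of the energy measures gives, for Borel sets $V$,
\begin{equation}\label{eq61}
\sum_{w\in\Lambda_s,\ K_w\subset V}(\osc_{K_w}u)^2\lesssim s^\theta\,\Gamma(u)(V).
\end{equation}
Every condenser has a test function in $\mcF$, so $\theta(Y)\geq\theta$ for every $Y$. Thus
\begin{equation}\label{eq62}
\theta_{K/J}\leq\theta\leq\theta_J
\end{equation}
for every non-trivial preserved $J$. This proves the last assertion of Theorem \ref{th1}.

To obtain a strict inequality we need one more lemma. Call a Borel set \emph{negligible} if no energy measure charges it.

\begin{lemma}\label{lemma61}
Let $Z_\eps$, $\eps>0$, be negligible compact sets. Then there is $\gamma>0$ with the following property. Let $Y$ be compact and $0<t_0\leq1$, and suppose that for all $w$, $y$ and $\eps$,
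\[\rho_w\leq t_0,\quad\Psi_wy\in Y,\quad\dist(y,\partial K)\geq\eps\qquad\Longrightarrow\qquad y\in Z_\eps.\]
Then $Y$ is negligible and $\theta(Y)\geq\theta+\gamma$.
\end{lemma}
\begin{proof}
Let $\eps$ be small, and fix test functions $\varphi=\varphi_{P,Q}\in\mcF$ for $(P,Q)\in\mcP_\eps$. Their energy measures live on $\{z:\dist(z,\partial K)\geq\eps\}$.

Let $z$ be such a point, $t\leq t_0$ and $w\in\Lambda_t$. Suppose that $\Psi_wz$ is within $\eta t$ of a point of $Y$, where $\eta<1$ is small in terms of $\eps$. By \textbf{(A2)} and \eqref{eq21}, that point has the form $\Psi_wy$, with $|y-z|<\eta/\rho_*\leq\eps/2$. So $y\in Z_{\eps/2}$. It follows that
\[\Gamma(\varphi^w)(U_{\eta t}(Y))\leq\rho_w^{-\theta}\,\Gamma(\varphi)\big(U_{\eta/\rho_*}(Z_{\eps/2})\big).\]
The last factor tends to $0$ with $\eta$. Choose $\eta$ so that it is at most $\eps^{\beta-\theta}$ for each of the finitely many $\varphi$. Now apply Lemma \ref{lemma41}, with $\mcE(\psi_y)\lesssim(\eps t)^{-\theta}$. For all $x$ and $t\leq t_0$ we obtain an $(x,t)$-cutoff $\psi$ with
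\[\mcE(\psi)\leq A_\eps t^{-\theta},\qquad\Gamma(\psi)(U_{\eta t}(Y))\lesssim\eps^{\beta-\theta}t^{-\theta}.\]
Form $I_t$ with these cutoffs. By \eqref{eq32} and \eqref{eq61}, we can fix $\eps$, and then $\eta$, independently of $Y$ and $t_0$, so that for $u\in\mcF$ and $t\leq t_0$,
\begin{equation}\label{eq63}
\mcE(I_tu)\lesssim\mcE(u),\qquad\Gamma(I_tu)(U_{\eta t}(Y))\leq\tfrac12\Gamma(u)(U_{Lt}(Y)).
\end{equation}

By the first bound, $I_tu\to u$ weakly in $\mcF$ as $t\to0$. The bounded non-negative quadratic form $u\mapsto\Gamma(u)(Y)$ is weakly lower semicontinuous. So $\Gamma(u)(Y)\leq\frac12\Gamma(u)(Y)$, and $Y$ is negligible.

Given a condenser $(P,Q)$, take a small $t_1\leq t_0$ and $u_0\in\mcF$ with values in $[0,1]$, equal to $1$ on $U_{5t_1}(P)$ and to $0$ on $U_{5t_1}(Q)$. Put $t_{n+1}=\eta t_n/L$ and $u_n=I_{t_n}u_{n-1}$. Since $\sum_{n\geq1}2t_n\leq4t_1$, each $u_n$ is a test function of $(P,Q)$. By \eqref{eq63}, $\Gamma(u_n)(U_{\eta t_n}(Y))\leq2^{-n}\mcE(u_0)$. Hence, by \eqref{eq61},
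\[E_s(u_n;Y)\lesssim2^{-n}s^\theta\mcE(u_0)\qquad\text{for }s<\eta t_n/2.\]
This proves the lemma with $\gamma=\log2/\log(L/\eta)$.
\end{proof}

Since $K_w^o\subset K^o$, the lemma applies to $Y=\partial K$ with all $Z_\eps=\emptyset$. Thus $\partial K$ is negligible.

\begin{proof}[Proof of Theorem \ref{th1}, (1) implies (2)]
Let $\mcE$ be the unique $\msG$-invariant standard form, and let $J$ be a non-trivial preserved relation. By \eqref{eq62} we may assume that $\theta_{K/J}=\theta$, and we must show that $\theta_J>\theta$.

Since $D_s^J\gtrsim s^{-\theta}$, there are functions $f_s$ with range $[0,1]$, constant on the classes, such that $E_s(f_s)\lesssim s^\theta$. By \eqref{eq34} and Lemma \ref{lemma34}(b), $E_t(f_s)\lesssim t^\theta$ for $s\leq t\leq1$. A subsequence therefore converges uniformly to a non-constant $f$ that is constant on the classes, and $f\in\mcF$ by \eqref{eq33}. As $\theta\geq\kappa$, Lemma \ref{lemma25} shows that $f(X_J)$ is a Lebesgue null set. Hence $\Gamma(f)(X_J)=0$.

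By \textbf{(J1)} and \eqref{eq25}, $X_J\subset\Psi_i^{-1}(X_J\cap K_i)\subset X_J\cup\partial K$. Since $\partial K$ is negligible, it follows that
\[\mcE'(u)=\mcE(u)+\Gamma(u)(X_J)\]
is self-similar. It is also strongly local, Markovian, $\msG$-invariant and comparable to $\mcE$. By uniqueness it is a multiple of $\mcE$. Evaluating at $f$ shows that $\mcE'=\mcE$, so $X_J$ is negligible.

By Lemma \ref{lemma24}, we can now apply Lemma \ref{lemma61} with $Z_\eps=X_J^\eps$, $Y=X_J^\delta$ and $t_0=\delta/2$, for each $\delta\leq1$. Since $\gamma$ does not depend on $\delta$, we conclude that $\theta_J\geq\theta+\gamma$.
\end{proof}

\section{Framed carpets and grid carpets}\label{sec7}

Framed carpets satisfy \textbf{(A1)}--\textbf{(A3)} and $\theta_K<1$, by Proposition \ref{prop21}(a). Here $\partial K$ is the boundary of the unit square. In this section $\msG$ contains the reflections in the two midlines. Call a preserved relation \emph{vertical} if each vertical side of $[0,1]^2$ lies in one class. Define \emph{horizontal} in the same way.

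\begin{lemma}\label{lemma71}
Let $J$ be a non-trivial preserved relation on a framed carpet.

(a). $J$ is not both vertical and horizontal.

(b). If a class meets a horizontal side of $[0,1]^2$ and is not contained in it, then $J$ is vertical. The same holds with the two directions exchanged.
\end{lemma}
\begin{proof}
(a). Otherwise each $\Psi_w\partial K$ lies in one class. The union of these sets over $w\in W_n$ is connected and contains $\partial K$, and it becomes dense as $n\to\infty$. So $J=K\times K$.

(b). By symmetry we may consider the bottom side. For large $n$, the class contains a continuum $Z\subset\{x_2\leq l^{-n}/2\}$ that joins the bottom side to the line $x_2=l^{-n}/2$. Among the cells of $W_n$, $Z$ meets only those of the bottom row. So \textbf{(J3)} applies to $\phi(x)=(\dist(l^nx_1,2\mathbb Z),l^nx_2)$, and by \textbf{(J2)} $\phi(Z)$ lies in one class.

This class contains a point $(a,0)$ and meets the horizontal midline. It is therefore invariant under the reflection in that line, and contains $(a,1)$. Apply \textbf{(J1)} in the leftmost column of level $m$. It shows that the points $(al^{-m},jl^{-m})$, $0\leq j\leq l^m$, are all related. Since $J$ is closed, the left side lies in one class. By symmetry so does the right side.
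\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $\msG$ be the full group of the square, and let $J$ be a non-trivial preserved relation. By symmetry and Lemma \ref{lemma71}(a), $J$ is neither vertical nor horizontal. By part (b), no class meets both $\partial K$ and $K^o$. So by Lemma \ref{lemma24}, $X_J^\delta$ is contained in $\bigcup_{w\in\Lambda_{\delta/2}}\Psi_w\partial K$, a finite union of segments. A Lipschitz function $u$ then has $E_s(u;X_J^\delta)=O(s)$. Hence $\theta_J\geq1>\theta_K\geq\theta_{K/J}$, and Theorem \ref{th1} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $\msG$ be generated by the two reflections, and write $N=N_1$ and $R=R_1$. Call a column of level $n$ \emph{full} if it contains $l^n$ cells. There are $N^n$ full columns, and $2\leq N<l$. The network defining $R$ is connected, since $K$ is. Shorting each vertical grid line shows that $R>1$.

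\medskip\noindent\textit{Sufficiency.} Let $J$ be a non-trivial preserved relation. Condition \textbf{(J3)} applies at every point of $X_J$ to the folding maps
\[\phi_n(x)=\big(\dist(l^nx_1,2\mathbb Z),\dist(l^nx_2,2\mathbb Z)\big).\]
If $x_2$ is not constant on some class, its image under a suitable $\phi_n$ joins the bottom and top sides, so $J$ is vertical. Likewise, if $x_1$ is not constant on some class, $J$ is horizontal. By Lemma \ref{lemma71}(a), exactly one of these happens. After exchanging the coordinates if necessary, $J$ is vertical and each class is a point or a vertical segment. We show that
\[\theta_J\geq\log_l(l/N)\quad\text{and}\quad\theta_{K/J}\leq\log_lR.\]
Since $NR<l$, Theorem \ref{th1} then gives existence and uniqueness.

Let $T=\{a:\{a\}\times[0,1]\subset K\}$. If $a\in T$ is not a multiple of $l^{-m}$, its column of level $m$ is full. So $T$ is covered by $\lesssim\sum_{m\leq n}N^m\lesssim N^n$ intervals of length $l^{-n}$. For $l^m\delta\geq2$ we have $\phi_m(X_J^\delta)\subset T\times[0,1]$. Hence $E_{l^{-n}}(u;X^\delta_J)=O(N^nl^{-n})$ for Lipschitz $u$, which is the first bound.

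Next let $u$ be constant on the classes. It is then constant on each vertical side of each cell. Let $\Delta_w$ be the difference of its values on the right and left sides of $K_w$. By the definition of $R$, we have $\Delta_w^2\leq R\sum_i\Delta_{wi}^2$. So $\Delta_w^2\leq R^{n-m}E_{l^{-n}}(u)$ for $w\in W_m$ and $m\leq n$. The values of $u$ on the left sides of $K_w$ and $K_{wj}$ differ by at most $\sum_i|\Delta_{wi}|$. Summing a geometric series gives $(\osc_Ku)^2\lesssim R^nE_{l^{-n}}(u)$, which is the second bound.

\medskip\noindent\textit{Necessity.} Let $\mcE$ be any standard form, with exponent $\theta=\theta_K$. We show that $R\leq l^\theta<l/N$. The other direction is identical.

Let $h$ be the equilibrium potential of the network, equal to $0$ on the left side and to $1$ on the right side. Let $h_i$ and $h_i+e_i$ be its values on the left and right sides of the $i$-th square. Then $\sum_ie_i^2=1/R<1$. Consider the set of $f\in C(K)$ that equal $0$ on the left side and $1$ on the right side, are constant on every vertical segment in $K$, and satisfy $f(x_1,x_2)=f(x_1,1-x_2)$. This set is closed and contains $x_1$. The rule $\tilde f\circ\Psi_i=h_i+e_if$ is consistent on the overlaps of the cells, and defines a contraction of this set into itself. Its fixed point satisfies $E_{l^{-n}}(f)=R^{-n}(\osc_Kf)^2$. Hence $l^\theta\geq R$.

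Suppose that $l^\theta\geq l/N$. Let $F\subset S$ consist of the $Nl$ squares in full columns of level $1$. In the bottom row, choose a square $j\notin F$ that shares a side with a square of $F$. Let $T_0$ be the Cantor set of abscissas that lie in a full column of every level, and let $\nu$ be its uniform self-similar probability measure. Put
\[m(v)=\int\big(v(a,1)-v(a,0)\big)\,d\nu(a),\qquad\text{so that}\qquad m(v)=\frac1N\sum_{i\in F}m(v\circ\Psi_i).\]

Take $u\in\mcF$ with $m(u)=1$. Let $i_1,i_2,\dots$ be independent and uniform in $F$, and put $v_n=l^nu\circ\Psi_{i_1\cdots i_n}$. Since $l/N\leq l^\theta$, self-similarity gives
\[\mathbb E[\mcE(v_n)]\leq\mcE(u),\qquad\sum_{n\geq0}\mathbb E[\mcE(v_n\circ\Psi_j)]\leq\mcE(u).\]
For the second bound, note that the words $wj$ with $w\in\bigcup_nF^n$ are pairwise incomparable.

By the first bound, the martingale $M_n=m(v_n)$ is bounded in $L^2$. It has mean $1$, so its limit $c$ is non-zero with positive probability. Also $\sum_n\mathbb E[(M_{n+k}-M_n)^2]<\infty$ for each $k$. Hence, almost surely, $l^km(v_n\circ\Psi_w)\to c$ for every $k$ and $w\in F^k$. Almost surely we also have $\liminf_n\mcE(v_n)<\infty$ and $\mcE(v_n\circ\Psi_j)\to0$.

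Fix an outcome with all these properties and $c\neq0$. After subtracting constants, a subsequence of $v_n$ converges uniformly to some $v$. This function is constant on $K_j$, and $m(v\circ\Psi_w)=cl^{-k}$ for all $w\in F^k$. Sum the last identity along part of a full column, and let the column shrink. This yields $v(a,y)-v(a,y')=c(y-y')$ for all $a\in T_0$. But one vertical side of $K_j$ has its abscissa in $T_0$, a contradiction.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop21}}

Since $\sum_i\rho_i^2<1$, condition \textbf{(A1)} holds in both cases.

(a). We have $\partial\Pi\subset\Sigma:=\bigcup_i\Psi_i\partial\Pi$. Hence $\partial K=\partial\Pi$ and $d_\partial=1$. Cells meet only along their boundaries, so $\bigcup_{w\in W_n}\Psi_w\partial\Pi$ is connected for each $n$.

The set $\Sigma$ is a connected finite union of segments. So any two of its points are joined in $\Sigma$ by a path of length comparable to their distance. The set $\Pi\setminus K$ is the disjoint union of the open sets $\Psi_w(\Pi\setminus\bigcup_i\Psi_i\Pi)$, whose boundaries lie in $\Psi_w\Sigma$. Given $x,y\in K$, replace each component of $[x,y]\setminus K$ by such a path in the corresponding $\Psi_w\Sigma$. This proves \textbf{(A2)}.

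To show that $\theta_K<1$ we adapt \cite[Lemma 7.2]{CQW}. For a side $e$ of $\Pi$, let $\Delta_eu$ be the difference of the values of $u$ at its endpoints. Put
\[p_0(u)=\sum_e|e|^{-1}(\Delta_eu)^2,\qquad p_n(u)=\sum_{w\in W_n}\rho_w^{-1}p_0(u\circ\Psi_w).\]
Each side of $\Pi$ is tiled by sides of cells, so $p_n\geq p_0$ by the Cauchy--Schwarz inequality. Equality requires the increments along each side of $\Pi$ to be proportional to length, and the increments along all other sides of cells to vanish.

Fix $n$ so large that each side $e$ contains a side of a cell that has no other side in $\partial\Pi$. Going around this cell shows that equality forces $\Delta_eu=0$. Both forms depend on finitely many values of $u$, so $p_n\geq(1+c)p_0$ for some $c>0$. Thus $\sum_{w\in W_n}\rho_w^{-\tau}p_0(u\circ\Psi_w)\geq p_0(u)$ for some $\tau<1$. Iterating until the ratios fall below $s$ gives $p_0(u)\lesssim s^{-\tau}E_s(u)$.

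Suppose that $\theta_K>\tau$. Take $u_s$ with range $[0,1]$ and $E_s(u_s)\leq2/D_s=o(s^\tau)$. By \eqref{eq34} and \eqref{eq35}, which do not use \textbf{(A3)}, a subsequence converges to a non-constant $u$. It satisfies $p_0(u\circ\Psi_w)=0$ for all $w$. By continuity, $u$ is constant on each $\Psi_w\partial\Pi$, and hence on $K$. This contradiction shows that $\theta_K\leq\tau<1$, so \textbf{(A3)} holds.

(b). Choose $n$ so that no side of $\Pi$ is covered by the polygons $\Psi_w\Pi$, $w\in W_n$. By convexity, each of them meets a side $e$ of $\Pi$ in a side, in a vertex, or not at all. So $K\cap e$ is the union of a finite set and of sets $\Psi_w(K\cap e')$, where the $e'$ are sides of $\Pi$ and the segments $\Psi_we'$ have total length less than $|e|$. Hence there is $\alpha\in(0,1)$ with $\sum|\Psi_we'|^\alpha\leq|e|^\alpha$ for each $e$. Iterate this decomposition until the lengths fall below $s$. This covers $\partial K$ by $O(s^{-\alpha})$ segments of length at most $s$ and $O(s^{-\alpha}\log(1/s))$ points. Thus $d_\partial\leq\alpha$. \qed

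\begin{thebibliography}{99}

\bibitem{BB} M.T. Barlow and R.F. Bass, \emph{The construction of Brownian motion on the Sierpinski carpet}, Ann. Inst. H. Poincar\'e Probab. Statist. 25 (1989), 225--257.

\bibitem{BBKT} M.T. Barlow, R.F. Bass, T. Kumagai and A. Teplyaev, \emph{Uniqueness of Brownian motion on Sierpi\'nski carpets}, J. Eur. Math. Soc. 12 (2010), 655--701.

\bibitem{CCQ} S. Cao, Z.-Q. Chen and H. Qiu, \emph{Homogenization of anisotropic diffusion on pre-Sierpi\'nski carpets}, arXiv:2609.04936.

\bibitem{CQ1} S. Cao and H. Qiu, \emph{Dirichlet forms on unconstrained Sierpinski carpets}, Probab. Theory Related Fields 189 (2024).

\bibitem{CQ2} S. Cao and H. Qiu, \emph{A Sierpinski carpet like fractal without standard self-similar energy}, Proc. Amer. Math. Soc. 151 (2023).

\bibitem{CQ3} S. Cao and H. Qiu, \emph{Uniqueness and convergence of resistance forms on unconstrained Sierpinski carpets}, preprint, 2024.

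\bibitem{CQW} S. Cao, H. Qiu and Y. Wang, \emph{Self-similar Dirichlet forms on polygon carpets}, arXiv:2206.00040.

\bibitem{CQW2} S. Cao, H. Qiu and Y. Wang, \emph{Self-similar Dirichlet form on pillow-type carpets--a short analytic construction}, arXiv:2601.10750.

\bibitem{CF} Z.-Q. Chen and M. Fukushima, \emph{Symmetric Markov processes, time change, and boundary theory}, Princeton University Press, 2012.

\bibitem{FOT} M. Fukushima, Y. Oshima and M. Takeda, \emph{Dirichlet forms and symmetric Markov processes}, 2nd ed., de Gruyter, 2011.

\bibitem{Ki1} J. Kigami, \emph{Resistance forms, quasisymmetric maps and heat kernel estimates}, Mem. Amer. Math. Soc. 216 (2012), no. 1015.

\bibitem{Ki2} J. Kigami, \emph{Conductive homogeneity of compact metric spaces and construction of $p$-energy}, Mem. Eur. Math. Soc. 5, 2023.

\bibitem{KO} J. Kigami and Y. Ota, \emph{Conductive homogeneity of locally symmetric polygon-based self-similar sets}, preprint, 2025.

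\bibitem{KZ} S. Kusuoka and X.Y. Zhou, \emph{Dirichlet forms on fractals: Poincar\'e constant and resistance}, Probab. Theory Related Fields 93 (1992), 169--196.

\bibitem{Me1} V. Metz, \emph{How many diffusions exist on the Vicsek snowflake?}, Acta Appl. Math. 32 (1993), 227--241.

\bibitem{Me2} V. Metz, \emph{The short-cut test}, J. Funct. Anal. 220 (2005), 118--156.

\bibitem{Na} S.B. Nadler, \emph{Continuum theory: an introduction}, Marcel Dekker, 1992.

\bibitem{Pe} R. Peirone, \emph{Uniqueness of eigenforms on fractals}, Math. Nachr. 287 (2014).

\bibitem{Sa} C. Sabot, \emph{Existence and uniqueness of diffusions on finitely ramified self-similar fractals}, Ann. Sci. \'Ecole Norm. Sup. (4) 30 (1997), 605--673.

\end{thebibliography}
\end{document}
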